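\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\NP}{\textbf{NP}}
\newcommand{\coNP}{co-\textbf{NP}}
\newcommand{\poly}{\mathrm{poly}}

\title{Algorithms for Contractibility of Compressed Curves\\ in Arbitrary 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that deciding whether a closed curve in a triangulated 3-manifold is contractible is in \coNP. The manifold is part of the input, and the curve may lie anywhere in it and may be given by a straight-line program. We also give an algorithm that is fixed-parameter tractable in the size of the manifold. It is deterministic unless a Sol summand is present, in which case derandomizing it would derandomize identity testing for skew circuits. Comparable bounds were known for curves on the boundary, where the problem now lies in \NP{} $\cap$ \coNP.

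The proof embeds a subgroup of bounded index of the fundamental group, by straight-line programs of polynomial size, in a group whose negative curvature can be checked locally. It uses no information about zeros of zeta functions, and so it also gives a geometric proof that 3-sphere recognition is in \coNP.
\end{abstract}

\section{Introduction}

A closed curve is \emph{contractible} if it can be shrunk continuously to a point. Deciding whether this is possible is the topological form of Dehn's word problem, and its difficulty depends sharply on the dimension: it takes linear time on surfaces~\cite{EW,LR} and is undecidable in 4-manifolds. In dimension three it is decidable thanks to geometrization~\cite{AFW}, but little is known about its complexity when the manifold is part of the input. Colin de Verdi\`ere and Parsa~\cite{CP} estimate that the bound implicit in the literature is at least triply exponential, and they give an exponential algorithm for a curve $\gamma$ on the boundary of a 3-manifold $M$. Chambers, Lazarus, de Mesmay and Parsa~\cite{CLMP} proved that this boundary problem is in \NP{} and can be solved in time $2^{O(|M|^3)}\poly(|\gamma|)$, even when $\gamma$ is \emph{compressed}, that is, given by a straight-line program of size $|\gamma|$. Both works rest on the Loop Theorem, which does not apply to curves in the interior.

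Our main result has no restriction on the position of the curve. We call $M$ \emph{Sol-free} if no prime summand of its orientation cover is a closed Sol manifold.

\begin{theorem}\label{t:main}
Given a triangulated compact $3$-manifold $M$ and a compressed closed curve $\gamma$ anywhere in $M$, deciding whether $\gamma$ is contractible is in \coNP. If $M$ is Sol-free, the problem can be solved deterministically in time $2^{\poly(|M|)}\poly(|\gamma|)$. For arbitrary $M$, it can be solved in the same time by a randomized algorithm with one-sided error.
\end{theorem}

\begin{corollary}\label{c:main}
Contractibility of compressed curves on the boundary of a $3$-manifold is in \NP{} $\cap$ \coNP. Recognition of the $3$-sphere is in \coNP.
\end{corollary}

The second statement was recently derived from a quasi-Riemann hypothesis~\cite{BS}, as we discuss below. Our proof is independent of that route.

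The exception for Sol reflects a known obstacle. K\"onig and Lohrey~\cite{KL} reduce polynomial identity testing for skew arithmetic circuits to the compressed word problem in the group generated by $z\mapsto(1+\sqrt2)z$ and $z\mapsto z+1$. This is the fundamental group of a Sol torus bundle. Removing the randomness from Theorem~\ref{t:main} would therefore put that identity testing problem in \textbf{P}, and extending the \NP{} bound of~\cite{CLMP} to all compressed curves would put it in \NP. One may still expect the problem to be in \NP{} for all Sol-free manifolds; we do not prove this. We have also not optimized our polynomials, and for boundary curves we do not claim an exponent smaller than that of~\cite{CLMP}.

Our certificates are built from finite objects that we call \emph{systems}, defined in Section~\ref{S:systems}. A system $\mathcal S$ is a graph of groups that imitates the geometric decomposition of a 3-manifold. It defines a group $G(\mathcal S)$, and a variant $G_p(\mathcal S)$ in which the parts imitating Sol manifolds, called \emph{Anosov nodes}, are reduced modulo a prime $p$. Theorem~\ref{t:main} follows from the next two results. The first concerns \emph{plain} manifolds, a class that contains a cover of bounded degree of every closed orientable 3-manifold (Lemma~\ref{L:plain}).

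\begin{theorem}\label{t:embed}
For every plain triangulated $3$-manifold $M$, there are a valid system $\mathcal S$ and an injective homomorphism $\pi_1(M)\to G(\mathcal S)$ given by straight-line programs, all of size polynomial in $|M|$. If $M$ is Sol-free, then $\mathcal S$ has no Anosov node.
\end{theorem}

\begin{theorem}\label{t:word}
Validity of a system can be tested in polynomial time. Given a valid system $\mathcal S$, a prime $p$ in binary and a compressed loop $w$, one can decide in polynomial time whether $w$ is trivial in $G_p(\mathcal S)$. The answer agrees with the answer in $G(\mathcal S)$ for all but $2^{\poly(|\mathcal S|+|w|)}$ primes, and for all primes if there is no Anosov node.
\end{theorem}

\subsection{Related work}

\subparagraph*{Certificates in 3-manifold topology}
Unknot recognition is in \NP~\cite{HLP} and in \coNP~\cite{La1}. More generally, Lackenby~\cite{La1,La2} certifies with hierarchies that the boundary of a 3-manifold is incompressible. This suggests another route to the first half of Corollary~\ref{c:main}, but hierarchies exist only in Haken manifolds.

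Kuperberg~\cite{Ku1} certifies knottedness by representations into $SL_2(\mathbb F_p)$, using the generalized Riemann hypothesis to find a small $p$, and Zentner~\cite{Ze} treats 3-sphere recognition in the same way. Baldwin and Sivek~\cite{BS} show that a uniform zero-free half-plane for Dedekind zeta functions suffices, and they report a formalized proof of this hypothesis by Cureton and Thorner. They note that they know of no other strategy for the 3-sphere. Such representations cannot detect every curve: they all kill the square of the fiber of a Seifert fibered homology sphere.

\subparagraph*{Word problems in a fixed group}
In each fixed 3-manifold group, the uncompressed word problem can be solved in nearly linear time~\cite{SZ}. The compressed word problem is solvable in polynomial time in each hyperbolic group, by Holt, Lohrey and Schleimer~\cite{HLS}, and in each group that is hyperbolic relative to free abelian subgroups, by Holt and Rees~\cite{HR}. These results do not control the dependence on the group. Section~\ref{S:words} proves a uniform version, whose dynamic programming step adapts the tethers of~\cite{HLS}. Section~\ref{S:systems} extends the known algorithms for free products and for splittings over finite groups~\cite{Lo}.

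\subparagraph*{Equations and compression}
Rips and Sela~\cite{RS} introduced canonical representatives to turn triangular relations in a hyperbolic group into equalities of words. Plandowski and Rytter~\cite{PR} showed that such equalities force minimal solutions to be highly compressible. We combine these two ideas. We also use Gromov's local-to-global principle~\cite{Pa,Ol}, Bowditch's fine graphs~\cite{Bo}, and bounds from real algebraic geometry, which were applied to hyperbolic structures in~\cite{Ku2}.

\subsection{Summary of our techniques}

Suppose first that $M$ is hyperbolic. Its volume is $O(|M|)$, so a net in its thick part yields a presentation of linear size relative to the abelian groups of the thin parts. This presentation satisfies a linear isoperimetric inequality with an \emph{absolute} constant. By the local-to-global principle, the inequality can be verified on diagrams of bounded size, hence in polynomial time. We call such a presentation a model, and we solve the compressed word problem uniformly in all models.

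The verifier never checks that the model describes $M$. It only checks that it has been given a homomorphism from $\pi_1(M)$ under which $\gamma$ survives. The difficulty is to write this homomorphism down, since an edge of $M$ may be exponentially long in the hyperbolic metric. The sides of a hyperbolic triangle approach each other exponentially fast, so we can code them by words that agree exactly outside a short central region. These equalities make the words compressible.

The same argument applies to the tree dual to the spheres and tori of a general manifold. It remains to bound numerical data such as filling slopes, Seifert invariants and gluing matrices. We avoid estimating them. The construction uses only polynomially many linear relations among these numbers, so we replace the numbers by the universal solution of those relations. The resulting group maps to the original target, and the homomorphism therefore stays injective.

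\section{Background}\label{S:background}

Throughout, \emph{bounded} means bounded by an absolute constant, and \emph{exponential} means at most $2^{\poly(n)}$, where $n$ is the size of the input. We use standard facts on Gromov hyperbolic graphs from~\cite{BH}; none of those we use requires local finiteness.

\subsection{3-dimensional manifolds}

All manifolds are compact. We write $|M|$ for the number of tetrahedra, and a curve is a closed walk in the 1-skeleton. We refer to~\cite{AFW} for the prime and JSJ decompositions and for geometrization.

A closed connected orientable 3-manifold is \emph{plain} if each prime summand is $S^2\times S^1$, has finite abelian fundamental group, is a torus bundle over the circle, or is cut by its JSJ tori (possibly none) into \emph{large pieces}. A large piece is either hyperbolic of finite volume or Seifert fibered over an orientable hyperbolic 2-orbifold. In the Seifert case the fiber is central. The fibers on the two sides of a JSJ torus are never parallel.

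\begin{lemma}\label{L:plain}
Every closed connected orientable $3$-manifold has a plain cover of bounded degree. If the manifold is Sol-free, so is the cover.
\end{lemma}

\begin{proof}
We first find such a regular cover for each prime summand. A spherical group has an abelian normal subgroup of bounded index, by Jordan's theorem. Flat, Nil and Sol manifolds are covered with bounded degree by torus bundles. In the remaining irreducible cases, view each twisted $I$-bundle over the Klein bottle as fibered over the M\"obius band. The orientation characters of the Seifert bases vanish on the JSJ tori, so they extend to a homomorphism to $\Z/2$. In the corresponding cover, the twisted $I$-bundles become collars of tori and the other pieces lift to large JSJ pieces.

Now embed all the deck groups in one symmetric group of bounded degree. This defines a homomorphism on the free product of the groups of the summands. The cover given by its kernel is a connected sum of copies of the chosen covers and of $S^2\times S^1$.
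\end{proof}

A representation of the group of a large piece is \emph{geometric} if it is the holonomy of a complete finite-volume hyperbolic structure on the piece, or on its base orbifold in the Seifert case. The target is $PSL_2(\mathbb C)$ or $PSL_2(\mathbb R)$, respectively. We use four known results.

\begin{itemize}
\item[(F1)] A closed orientable triangulated 3-manifold contains polynomially many disjoint normal spheres, with exponentially many normal disks, such that cutting along them and capping off leaves irreducible manifolds \cite[Section~5]{JT}, \cite[Section~6]{HLP}.
\item[(F2)] A closed orientable irreducible triangulated 3-manifold has polynomially many JSJ tori, and they can be made normal with exponentially many normal disks~\cite{Mi}; see also~\cite[Section~11]{La1}.
\item[(F3)] The geometric representations of a large piece form an open and closed subset of the representations that send all boundary elements to parabolic or trivial elements. Openness is local rigidity or, for a Seifert piece, stability of finite-area Fuchsian groups; the central fiber stays trivial under small deformations. Closedness follows from the theorem of Chuckrow and J{\o}rgensen on limits of discrete faithful representations. See~\cite{We,Ka}.
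\item[(F4)] Consider a real algebraic set defined by $n$ integer polynomials in $n$ variables, with degrees and coefficient bit-sizes at most $n$. Each of its connected components contains a point of norm at most $2^{2^{\poly(n)}}$~\cite{BR}.
\end{itemize}

\subsection{Curve and group representations}

\subparagraph*{Graphs of groups}
A \emph{path} in a graph of groups is a word $g_0t_1g_1\cdots t_\ell g_\ell$, where $t_1\cdots t_\ell$ is a walk in the graph and each \emph{syllable} $g_i$ lies in the group of the vertex visited. Paths are identified under \emph{slides}, which move an element of an edge group across its edge, and \emph{cancellations}, which replace $tq\bar t$ by $q$ when $q$ is in the group of $t$. A path is \emph{reduced} if no cancellation applies. Reduced paths trace geodesics in the Bass--Serre tree, and two of them are equal exactly when they differ by slides~\cite{Se}.

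\subparagraph*{Straight-line programs}
A \emph{straight-line program} is an acyclic grammar producing one word, with productions $A\to BC$ or $A\to a$. Our alphabets have an involution, possibly with fixed points, and $\bar w$ is $w$ read backwards with each letter inverted. Lengths, reversals, longest common prefixes and leftmost occurrences of one compressed word in another are computable in polynomial time. A grammar whose productions may also extract factors can be converted to a straight-line program in polynomial time. See~\cite{Lo} for these facts.

The next lemma is the relation between factor counts and Lempel--Ziv parsing from~\cite{RRRS}.

\begin{lemma}\label{L:factors}
Suppose that a word $w$ of length $L$ has at most $Dk$ distinct factors of length $k$, for every $k\geq1$. Then $w$ has a straight-line program of size $\poly(D,\log L)$, which can be computed in polynomial time from any program for $w$.
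\end{lemma}

\begin{proof}
Cut $w$ from left to right into phrases. Each phrase, except perhaps the last, is the shortest factor at the current position that has no occurrence starting earlier. A window containing such a phrase is itself a leftmost occurrence. Counting windows of length $2k$, we see that at most $2Dk+2k$ positions lie in such phrases of length at most $k$. Hence at most $4D+4$ of them have length in $(k/2,k]$, and there are $O(D\log 2L)$ phrases in all. They can be found by binary search and pattern matching. Apart from its last letter, each phrase is a prefix of a power of a factor of the preceding text, so it takes $O(\log 2L)$ productions with factor extraction.
\end{proof}

A presentation $Y$ is \emph{triangular} if its relators have length three, and $\langle Y\rangle$ denotes its group. Any presentation can be made triangular at linear cost, by adding generators for the prefixes of relators. Let $\phi:\langle Y\rangle\to H$ be a homomorphism, and regard $H$ as an alphabet with inversion. A \emph{coding} of $\phi$ assigns to each generator $y$ a word $\theta(y)$ over $H$ with product $\phi(y)$, where $\theta(y^{-1})=\overline{\theta(y)}$, and declares some positions in these words \emph{special}. For each relator $y_1y_2y_3$ we require factorizations
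\[
\theta(y_i)=a_i\,c_i\,\bar a_{i+1}\qquad(i\in\Z/3)
\]
in which all positions of the \emph{central words} $c_i$ are special. Let $H^\sharp$ be the group generated by the letters in special positions, subject only to the relations $h\bar h=1$ and $c_1c_2c_3=1$. The following lemma adapts the argument of~\cite{PR}.

\begin{lemma}\label{L:coding}
Suppose that the words of a coding have length at most $L$, and that there are at most $m$ generators, relators and special positions. Then $\phi$ factors as
\[
\langle Y\rangle\longrightarrow H^\sharp*Q\longrightarrow H,
\]
where $Q$ is a free product of $O(m)$ copies of $\Z$ and $\Z/2$. The first map is given by programs of size $\poly(m,\log L)$, and sends $y$ to $\theta(y)$ if all positions of $\theta(y)$ are special. The second map sends each generator of $H^\sharp$ to itself.
\end{lemma}

\begin{proof}
A \emph{gap} is a place between two consecutive letters of some $\theta(y)$, or at one of its ends. The two occurrences of each $a_i$ define a \emph{pairing} between two intervals of gaps. Call a gap a \emph{cut} if it is an end of a word, an end of one of these intervals, or adjacent to a special position. There are $O(m)$ cuts. Mark every gap that some sequence of pairings carries to a cut. The marked gaps divide the words into \emph{blocks}, and pairings carry blocks to blocks.

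Take a run of $k$ consecutive blocks and a sequence of pairings carrying its first gap to a cut. As long as the run contains no cut, it lies entirely in the domain of any pairing defined at that gap. So the run can be carried to one that contains a cut. It follows that only $O(mk)$ distinct sequences of words occur as runs of $k$ blocks.

Take the $O(m)$ words spelled by blocks, and their reversals, as a new alphabet. Those that are not special letters generate $Q$, subject to $b\bar b=1$. The factorizations $a_ic_i\bar a_{i+1}$ persist over the new alphabet, with the same $c_i$, so the rewritten words define a homomorphism to $H^\sharp*Q$. They have small programs by Lemma~\ref{L:factors}. Sending each block to its product in $H$ recovers $\phi$.
\end{proof}

\section{Models and a local test}\label{S:models}

In this section we describe the groups that stand in for the large pieces. Two absolute constants $\ell_0$ and $C_0$ will be fixed in Section~\ref{S:lattices}. A \emph{model} $X$ consists of:
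\begin{itemize}
\item a finite connected graph of groups with trivial edge groups, in which each vertex group $P_v$ is an abelian group $A$ or a generalized dihedral group $A\rtimes\{\pm1\}$, and a base vertex $o$ with trivial group;
\item finitely many closed paths, the \emph{relators}, each with between $1$ and $\ell_0$ edges;
\item an abelian group $Z$, and a \emph{weight} $z_r\in Z$ for each relator $r$.
\end{itemize}
In a model we call syllables \emph{labels}, and the length $|w|$ of a path is its number of edges. When a model is an input, its abelian groups are given as finite sums of cyclic groups, with all integers in binary.

Let $F$ be the groupoid of paths and $\Gamma$ its quotient by the relators. The \emph{extended groupoid} $\widetilde\Gamma$ is the quotient of $F\times Z$ by the relations $r=z_r$. The \emph{development} $\widehat X$ is the quotient of the Bass--Serre tree by the normal closure of the relators. We attach to it a 2-cell for each relator $r$ and each element of $\Gamma$ leading from $o$ to the start of $r$. Distances are measured in the 1-skeleton.

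We use diagrams with labeled corners, following Howie~\cite{Ho}. A \emph{diagram} is a finite contractible planar 2-complex whose 1-skeleton maps to the graph of $X$, with an element of the appropriate $P_v$ in every corner, including the outer corners. Each face must read a relator or its inverse, and the product of the labels around each vertex must be trivial. The outer corners and edges spell the closed path that bounds the diagram. A \emph{singular sphere} is defined in the same way on a sphere, except that the product is nontrivial at exactly one vertex.

Given a constant $K$, the model is \emph{valid} if:
\begin{itemize}
\item[(V1)] there is no singular sphere with at most $K$ faces;
\item[(V2)] if $w$ bounds a diagram that is a disk with at most $K$ faces, then $w$ bounds a diagram with at most $C_0|w|$ faces;
\item[(V3)] every 2-cycle of $\widehat X$ with at most $K$ faces, counted with multiplicity, has total signed weight zero.
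\end{itemize}

\begin{proposition}\label{P:test}
There are absolute constants $K$, $C_1$ and $\delta$ such that, in every valid model:
\begin{enumerate}
\item[(a)] each $P_v$ embeds in $\Gamma$, and $Z$ embeds in $\widetilde\Gamma$;
\item[(b)] every closed path $w$ that is trivial in $\Gamma$ bounds a diagram with at most $C_1|w|$ faces;
\item[(c)] geodesic triangles in $\widehat X$ are $\delta$-thin.
\end{enumerate}
Validity can be tested in polynomial time. It depends on the groups $P_v$ and $Z$ only through which products of boundedly many relator labels, or of boundedly many weights, are trivial (inverses allowed).
\end{proposition}

\begin{proof}
The \emph{area} of $w$ is the least number of conjugates of relators and their inverses whose product is $w$ in $F$. We first recall a dichotomy that holds in any model: if $w$ has area $a$, then either $w$ bounds a diagram with at most $a$ faces, or there is a singular sphere with at most $a$ faces.

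To see this, realize $F$ by the graph with a $K(P_v,1)$ attached at each vertex. The product of conjugates gives a map from a disk with $a$ holes, in which the midpoints of edges pull back to arcs and circles. Consider their union with the holes and the outer boundary. If it is connected, its dual is the required diagram. Otherwise take an innermost component missing the outer boundary. A curve surrounding it reads an element of some $P_v$. If this element is trivial, we redefine the map inside the curve and erase the component. If not, the dual of the component is a singular sphere.

We use the local-to-global principle in the following form~\cite{Pa}, \cite[Appendix~A]{Ol}. Given $\ell_0$ and $C_0$, there are $K_0$ and $C_1$ with this property. Let $D$ be a contractible planar complex with faces of length at most $\ell_0$, in which every subdisk $D'$ with at most $K_0$ faces has at most $C_0|\partial D'|$ faces. Then $D$ has at most $C_1|\partial D|$ faces.

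Take $K\geq\max(K_0,2C_1)$. Call a diagram minimal if its number of faces is the area of its boundary. Subdisks of minimal diagrams are minimal, so by (V2) every minimal diagram $D$ has at most $C_1|\partial D|$ faces. Suppose that singular spheres exist, and take one with the least number $a$ of faces. Slitting an edge at its exceptional vertex gives a diagram of perimeter two, whose boundary reduces in $F$ to a nontrivial label $p$. The path $p$ of length zero bounds no diagram, so by the dichotomy its area is exactly $a$. The slit diagram is thus minimal, and $a\leq2C_1$ contradicts (V1).

Hence there are no singular spheres. The dichotomy now gives (b) and the injectivity of the $P_v$. Statement (c) follows from (b) by~\cite[III.H.2.9]{BH}.

Next we show that 2-cycles of bounded size generate $H_2(\widehat X)$. Let $\mathcal R$ be a Rips complex of $\widehat X$ whose parameter is a large enough constant, so that $\mathcal R$ is contractible. Using (b), choose chain maps $f:C_{\leq2}(\widehat X)\to C_*(\mathcal R)$ and $f':C_{\leq2}(\mathcal R)\to C_*(\widehat X)$ fixing the vertices, and a map $s:C_1(\widehat X)\to C_2(\widehat X)$ with $\partial s=1-f'f$, all sending cells to chains of bounded size. Let $c$ be a 2-cycle. Then $c-f'fc$ is a sum of the bounded cycles $e-f'fe-s\partial e$ over its faces $e$. Also $fc$ is a sum of boundaries of tetrahedra, so $f'fc$ is a sum of bounded cycles.

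After enlarging $K$, condition (V3) therefore gives every 2-cycle weight zero. For $w$ trivial in $\Gamma$, let $\omega(w)$ be the weight of any 2-chain bounded by its lift. This is a homomorphism, invariant under conjugation, with $\omega(r)=z_r$. So $\widetilde\Gamma$ is the quotient of $F\times Z$ by the pairs $(w,-\omega(w))$, and $Z$ embeds.

Finally, there are polynomially many diagrams and singular spheres of bounded size in which every edge lies on a face, since the inner labels determine the outer ones. The same holds for diagrams of bounded size with a prescribed boundary. This lets us test (V1) and (V2). Once they hold, (b) lets us compare paths of bounded length in $\Gamma$ by enumerating diagrams. For (V3) it suffices to consider cycles whose faces are connected through edges. Up to translation, the faces of such a cycle are located by paths of bounded length whose labels are bounded products of relator labels, so these cycles can be enumerated as well. All the equations tested are of the kind stated.
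\end{proof}

\section{Normal forms for compressed words in a model}\label{S:words}

Fix a valid model. Order edges arbitrarily, and order the labels in each vertex group lexicographically by their coordinates. A path is \emph{geodesic} if it lifts to a geodesic of $\widehat X$. The \emph{normal form} $\nu(g)$ is the lexicographically least geodesic path representing $g$ in $\Gamma$; we will see that there are only finitely many such paths. Trivial labels count as letters, so labels and edges alternate.

\begin{proposition}\label{P:normal}
Given a valid model and a program with $m$ productions spelling an element $g$ of $\widetilde\Gamma$, one can compute in polynomial time a program for $\nu(g)$ and the element $z\in Z$ with $g=\nu(g)z$. The coordinates of $z$ and of the labels of $\nu(g)$ have at most $O(m)$ more bits than the largest integer in the input.
\end{proposition}

We begin with paths of bounded length.

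\begin{lemma}\label{L:bounded}
Given a path $u$ of bounded length, one can list in polynomial time all geodesic paths $v$ equal to $u$ in $\Gamma$, together with $u\bar v\in Z$. Each label of $v$ is a product of boundedly many labels of $u$, relator labels and their inverses.
\end{lemma}

\begin{proof}
The path $u\bar v$ bounds a diagram of bounded size. Since $v$ is embedded in $\widehat X$, it visits each vertex of the diagram at most once. The equation at that vertex determines the label of $v$ from the other labels. So we can enumerate the diagrams and add up their weights.
\end{proof}

Call a path \emph{short} if its length is at most a constant $\kappa$ and each of its labels is a product of at most $\kappa$ relator labels or their inverses. The set $\mathcal B$ of short paths has polynomial size. When a path from $o$ is lifted to $\widehat X$, the elements of $\Gamma$ represented by its prefixes are its \emph{frames}. The frames just before and after an edge depend only on that edge of $\widehat X$, because edges have trivial stabilizers. Two frames are \emph{close} if they differ by a short path.

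\begin{lemma}\label{L:fellow}
For a large enough absolute constant $\kappa$, the following holds. Let $u,v$ be geodesics in $\widehat X$, let $e$ be an edge of $u$, and let $u_0$ be the part of $u$ within distance $10\delta+1$ of $e$. Suppose that each end of $u_0$ either lies on $v$, or is at distance $10\delta+1$ from $e$ and at most $10\delta$ from $v$. Then $v$ has an edge that joins the same two spheres about the start of $u$ as $e$ does, and whose frames are close to those of $e$.
\end{lemma}

\begin{proof}
We may assume that $e$ is not on $v$. Join the ends of $u_0$ to $v$ by shortest paths and close up along $v$. The two connecting paths do not cross between the two spheres. The resulting closed walk has bounded length and uses $e$ once, so it contains an embedded circuit through $e$. This circuit crosses between the spheres a second time, necessarily along an edge of $v$. It bounds a diagram of bounded size, which is a disk because the circuit is embedded. Each label of the circuit is therefore a bounded product of relator labels and their inverses.
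\end{proof}

Let $a_1\cdots a_k$ and $a'_1\cdots a'_k$ be factors of paths, with edges in the same positions. A \emph{ladder} between them is a sequence of short paths $b_0,\dots,b_k$ with $a_ib_i=b_{i-1}a'_i$ in $\Gamma$. Its \emph{ends} are $b_0$ and $b_k$. Write $(y|z)_x$ for the Gromov product, and put $\kappa'=10\delta+2$. Lemma~\ref{L:fellow} and thinness of triangles give:
\begin{itemize}
\item[($\dagger$)] Suppose that two geodesic paths start with the same frame at $x$ and end at $y$ and $z$. For $i\leq(y|z)_x-\kappa'$, their first $2i$ letters are joined by a ladder with $b_0=1$.
\end{itemize}
Likewise, two geodesic paths representing the same element are joined by a ladder with trivial ends. So there are finitely many of them, as claimed. Note also that a factor of a normal form is the least word that represents its value and has the same pattern of edges and labels.

\begin{lemma}\label{L:ladder}
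Given a compressed factor $u$ of a path and $b,b'\in\mathcal B$, one can compute in polynomial time a program for the least word $v$ joined to $u$ by a ladder with ends $b,b'$, or report that there is none. One can also compute $ub'\bar v\bar b\in Z$.
\end{lemma}

\begin{proof}
We solve the problem for every nonterminal and every pair of ends. Single letters are handled by Lemma~\ref{L:bounded}. For a production $U\to U_1U_2$, we concatenate the solutions for $(U_1,b,b'')$ and $(U_2,b'',b')$ and keep the least result over $b''\in\mathcal B$. The elements of $Z$ add. The size of the program grows by a factor of at most $|\mathcal B|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:normal}]
We compute $\nu(A)$ for each nonterminal $A$ in turn, using Lemma~\ref{L:bounded} at the leaves. Let $A\to BC$ be a production. Lift $u=\nu(B)$ to a geodesic from $x$ to $y$, and $v=\nu(C)$ to the geodesic continuing it from $y$ to $z$.

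Let $t$ be the largest integer such that the first $2t$ letters of $\bar u$ and of $v$ are joined by a ladder with $b_0=1$. Such a ladder with last end $b$ exists exactly when Lemma~\ref{L:ladder}, applied to the prefix of $\bar u$, returns the prefix of $v$. So we can find $t$ and $b$ by binary search. By ($\dagger$) and the triangle inequality, $(x|z)_y-\kappa'-1\leq t\leq(x|z)_y+\kappa$. Deleting the two matched parts gives $uv=u_1bv_1$ in $\Gamma$, where $u_1$ is a prefix of $u$ and $v_1$ is a suffix of $v$.

Now apply ($\dagger$) at $x$ and at $z$. It shows that $\nu(A)=w_1w_2w_3$, where $w_1$ is joined by a ladder to $u_1$ with a bounded number of final letters removed, $w_3$ is joined by a ladder to $v_1$ with a bounded number of initial letters removed, and $w_2$ has bounded length. The outer ends of these ladders are trivial. Given their inner ends, Lemma~\ref{L:ladder} computes $w_1$ and $w_3$. The word $w_2$ is then the normal form of an explicit path of bounded length, made of the two inner ends, the removed letters and $b$.

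We try all pairs of inner ends. Every candidate represents $uv$, so the least among the shortest candidates is $\nu(A)$. Each identity used comes with its correction in $Z$. The new labels are bounded products of old labels and relator labels, and the total correction is a sum of $2^{O(m)}$ weights and input letters. This gives the bounds on bit-sizes.

To keep the programs small, we apply Lemma~\ref{L:factors} after every production. It remains to show that $u=\nu(A)$ has $O(mk|\mathcal B|^2)$ distinct factors of length $k$. It suffices to count factors $\sigma$ that begin and end with an edge, have $k$ edges, and lie more than a large constant $\mu$ from both ends of $u$.

Project $\widehat X$ to $u$ by nearest points. Call a vertex \emph{left} or \emph{right} if it projects more than $\mu$ before or after $\sigma$, respectively. The path spelled by $A$ goes from a left vertex to a right vertex. Descend its derivation tree for as long as some child has this property. We cannot reach a leaf, since adjacent vertices have projections at bounded distance. So we stop at a production $A'\to B'C'$ whose middle vertex is neither left nor right.

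By hyperbolicity, the corresponding lift of $\nu(A')$ passes within $10\delta$ of every point of $u$ within $10\delta+1$ of $\sigma$. Moreover, its point $c$ nearest to the middle vertex is at bounded distance from $\sigma$. The position of $c$ in $\nu(A')$ depends only on the production. By Lemma~\ref{L:fellow}, the first and last frames of $\sigma$ are close to two frames of $\nu(A')$. These lie within $k+O(1)$ of $c$ and at distance $k\pm O(1)$ from each other. So the value of $\sigma$ in $\Gamma$ is determined by one of $m$ productions, one of $O(k)$ pairs of positions, and two short paths. A factor of a normal form is determined by its value and its pattern, which proves the count.
\end{proof}

\section{Triviality for compressed words in a system}\label{S:systems}

Torus bundles need a separate description. A \emph{bundle group} is specified by a finite presentation with generating set $Y$, a homomorphism $\chi$ from the presented group to $\Z$, an integer $\tau$ and a field $\mathbb K$. Let $R=\mathbb K[x]/(x^2-\tau x+1)$, and let $\Z$ act on $R$-modules by powers of $x$. Send each generator $y$ to $(e_y,\chi(y))\in R^Y\rtimes\Z$. The relators are sent into $R^Y$, and we let $W$ be the quotient of $R^Y$ by the submodule they generate. The bundle group is $W\rtimes\Z$, and we only consider its elements given by words in $Y$. It is \emph{Anosov} if $|\tau|>2$.

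A \emph{system} $\mathcal S$ is a finite connected graph whose \emph{nodes} carry models or bundle groups, and whose \emph{links} are of two kinds.
\begin{itemize}
\item A \emph{sphere link} has trivial group. At a model, it is attached to the base vertex.
\item A \emph{torus link} is attached to vertices $v^-,v^+$ of models with weight groups $Z^-,Z^+$. Its group is $E=Z^-\oplus Z^+\oplus E_0$, where the summands are free abelian with given bases. We require $P_{v^-}=Z^+\oplus E_0$ and $P_{v^+}=Z^-\oplus E_0$, so that $E=P_{v^\pm}\times Z^\pm$.
\end{itemize}
No vertex of a model carries two ends of torus links, and base vertices carry none. The system is \emph{valid} if all its models are. By Proposition~\ref{P:test}(a) it is then a graph of groups, in which a syllable at a model is an element of $\widetilde\Gamma$ between two attaching vertices. We write $G(\mathcal S)$ for its fundamental group when $\mathbb K=\Q$ at all bundle nodes, and $G_p(\mathcal S)$ when $\mathbb F_p$ is used instead at the Anosov nodes.

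\begin{proof}[Proof of Theorem~\ref{t:word}]
Validity is tested by Proposition~\ref{P:test}. Compressed syllables in a model can be compared by Proposition~\ref{P:normal}. In a bundle group we evaluate the program and use linear algebra. This takes polynomial time over $\mathbb F_p$, and also over $\Q$ if $|\tau|\leq2$, since the coefficients of $x^k$ are then $O(|k|+1)$. A syllable starting at $v^\pm$ lies in $E$ exactly when its normal form has length zero, and we then know its coordinates.

We now single out one reduced path in each class of paths between base vertices. At a torus link in a reduced path, let $g^-$ and $g^+$ be the adjacent syllables, both read away from the link. Their normal forms have positive length, since otherwise a cancellation would apply. Let $\lambda(g^\pm)\in P_{v^\pm}$ be the first label of $\nu(g^\pm)$. It is the least first label of a geodesic to the final vertex of $g^\pm$ in the development. So it does not change when $g^\pm$ is multiplied on the right by a label or by an element of $Z^\pm$. Since the order on $P_{v^\pm}$ is invariant under translations, $\lambda(pg^\pm)=p+\lambda(g^\pm)$.

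Sliding $q\in E$ across the link therefore adds to $\lambda(g^\pm)$ the projection of $q$ to $P_{v^\pm}$, and slides at other links have no effect. There is a unique $q$ after which $\lambda(g^-)=0$ and the $Z^-$-component of $\lambda(g^+)$ is zero. Performing this slide at every torus link gives a unique \emph{normalized} path, and normalization commutes with reversal.

If two geodesics in the Bass--Serre tree share their first $j$ edges, they have reduced paths with a common prefix through the $j$th link. The slide at a link depends only on the two adjacent syllables, so their normalized paths agree through the $(j-1)$st link.

After inserting fixed paths inside the models, we may assume that every nonterminal spells a path between base vertices, and that each leaf crosses at most one link. We compute the normalized path of each nonterminal as a compressed word whose letters are links and syllables. The syllables are stored in one auxiliary program, and equal syllables receive the same name.

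Let $u$ and $v$ be normalized. To normalize $uv$, delete from $\bar u$ and $v$ their longest common prefix that ends with a link, and multiply the two syllables that then meet. By the observation on common prefixes, at most one further cancellation applies. After it the path is reduced, and only the two links next to the new syllable need a slide. The result consists of a prefix of $u$, boundedly many new letters and a suffix of $v$.

Each new syllable is a product of boundedly many old syllables and explicit elements of link groups. If the input has $m$ productions, both grammars thus have $O(m)$ productions. By Proposition~\ref{P:normal}, each step increases the largest bit-size by $O(m)$. So the algorithm runs in polynomial time. The loop is trivial exactly when its normalized path is a single trivial syllable.

For the last assertion, run the algorithm in $G(\mathcal S)$ with an oracle for the Anosov nodes. It asks polynomially many questions. Each compares the ranks of two integer matrices of polynomial dimensions whose entries have exponentially many bits. The answer is the same modulo $p$ unless $p$ divides one of two nonzero minors. Outside an exponential set of primes, the run in $G_p(\mathcal S)$ is therefore identical.
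\end{proof}

\section{From lattices to models}\label{S:lattices}

In this section, $\Lambda$ is a lattice in $PSL_2(\mathbb R)$ or a torsion-free lattice in $PSL_2(\mathbb C)$. It acts on hyperbolic space $\mathbb H$ of dimension two or three, with covolume at most $V$, where $V\geq1$.

\begin{proposition}\label{P:lattice}
For suitable absolute constants $\ell_0$ and $C_0$, the group $\Lambda$ is the group at $o$ of a valid model with $Z=0$ and $O(V)$ edges and relators. Each cusp corresponds to a vertex carrying its maximal parabolic subgroup. The other vertex groups are cyclic or infinite dihedral.
\end{proposition}

\begin{proof}
Call $g\neq1$ \emph{small at $x$} if it moves every point of the unit ball about $x$ by at most $\varepsilon$. By the Zassenhaus lemma~\cite{Ka}, there is an absolute $\varepsilon$ such that elements of $\Lambda$ that are small at points within distance $100$ generate a nilpotent group. In our lattices, they then lie in the same maximal abelian subgroup.

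For each maximal abelian subgroup, the set of points where one of its elements is small is empty, a horoball, a ball about a fixed point, or a tube about an axis. We call the nonempty sets \emph{cores}, and their open $2$-neighborhoods \emph{thin regions}. Thin regions are convex and more than $90$ apart, and their stabilizers are as in the statement. A point outside all thin regions is \emph{thick}. By compactness, the number of elements of $\Lambda$ moving a thick point by at most $r$ is bounded in terms of $r$.

Choose a maximal $1$-separated set of nonsingular points in the quotient of the thick part, and call its preimages \emph{net points}. By volume there are $O(V)$ orbits of them, and a ball of bounded radius contains boundedly many. Let $\widehat X$ be the graph whose vertices are the net points and the thin regions, with one edge from each net point to each other vertex within distance $10$. It is connected, and $\Lambda$ acts freely on its edges, without inversions. The quotient is a graph of groups with $O(V)$ edges and trivial edge groups. Any net point can serve as $o$.

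The graph $\widehat X$ is uniformly quasi-isometric to $\mathbb H$ with the thin regions coned off. Coning off convex sets preserves hyperbolicity with uniform constants~\cite{Bo,KR}. So there is an absolute $\ell_0$ such that every closed walk of length $\ell$ is a product of at most $\ell$ conjugates of closed walks of length at most $\ell_0$. We take as relators one embedded circuit of length at most $\ell_0$ from each orbit, and we put $C_0=\ell_0$. The model then has group $\Lambda$ and development $\widehat X$. Its vertex groups embed, so it has no singular spheres, and (V2) follows from the dichotomy in the proof of Proposition~\ref{P:test}.

It remains to count the relators. Suppose that an embedded circuit of length at most $\ell_0$ passes through a thin region $U$. Nearest-point projection to $U$ is $1$-Lipschitz, and it sends every other thin region to a set of bounded diameter. Projecting the rest of the circuit shows that the two net points next to $U$ are at bounded distance. Hence all net points of the circuit lie in a ball of bounded radius, and each net point is on boundedly many such circuits.
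\end{proof}

For $a,b\in\mathbb H$, let $D(a,b)$ be the distance in $\widehat X$ between vertices nearest to $a$ and to $b$. For $g\in\Lambda$, put $\|g\|=D(o,go)$. Call a point \emph{shallow} if it is within distance $1$ of a thick point.

\begin{lemma}\label{L:shallow}
Let $s$ be the least number of unit intervals covering the shallow points of the geodesic $[a,b]$. Then $1+s$ and $1+D(a,b)$ agree up to a bounded factor.
\end{lemma}

\begin{proof}
Each complementary interval lies in one thin region, so $D(a,b)=O(1+s)$. Conversely, $a$ and $b$ are joined by a chain of $O(1+D(a,b))$ geodesic segments, each of bounded length or contained in a core. Their projections cover $[a,b]$. A segment passes within $1/2$ of every point of its projection, except within bounded distance of the ends of the projection. Points within $1/2$ of a core are not shallow, so each segment accounts for boundedly many unit intervals.
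\end{proof}

The next proposition plays the role of the canonical representatives of~\cite{RS}. Its proof is direct because we can afford central words of length logarithmic in $L$.

\begin{proposition}\label{P:coding}
Let $Y$ be a triangular presentation with at most $n$ generators and relators, and let $\phi:\langle Y\rangle\to\Lambda$ satisfy $\|\phi(y)\|\leq L$ for all generators, where $L\geq2$. Then $\phi$ has a coding such that:
\begin{itemize}
\item $\theta(y)$ has $O(n(1+\|\phi(y)\|))$ letters $h$, each with $\|h\|=O(V+\|\phi(y)\|)$;
\item each central word has $O(n\log(nL))$ letters $h$, each with $\|h\|=O(V+\log(nL))$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\beta=c/n$ and $\eta=c\beta/(n^2L)$ for a small absolute constant $c$. Each relator gives a geodesic triangle with vertices $x_1,x_2,x_3$ in the orbit of $o$. Let $\ell_i$ be the distance from $x_i$ to the adjacent points where the inscribed circle touches the sides. The points at distance $s\leq\ell_i$ from $x_i$ on the two sides at $x_i$ are $O(e^{s-\ell_i})$ apart. So there is $t=O(\log(nL))$ such that they are within $\eta$ whenever $s\leq\ell_i-t$.

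On $[x_i,x_{i+1}]$, take the last interval of length one that consists of thick points and ends at distance at most $\ell_i-t-2$ from $x_i$. If it exists, we choose a point $m_i$ in it, and we call all translates of the chosen points \emph{marks}. Otherwise we put $m_i=x_i$ and create no mark. Between $m_i$ and distance $\ell_i-t-2$, the side consists of at most one passage through a thin region and pieces of bounded length. Hence $D(m_i,m_{i+1})=O(t)$.

We choose the points one at a time, so that marks have trivial stabilizers and distinct marks are at least $\beta$ apart. This is possible if $c$ is small. Indeed, each of the at most $3n$ earlier orbits has boundedly many points near the interval, so together they exclude length $O(n\beta)$. An element $g\neq1$ moving a thick point by less than $\beta$ has bounded finite order, because its first $1/\beta$ powers move that point by at most $1$. The point is then within $O(\beta)$ of the fixed point of $g$. There are boundedly many such fixed points near the interval, so they exclude length $O(\beta)$.

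By Lemma~\ref{L:shallow}, there are $O(n^2L)$ pairs consisting of a segment $[o,\phi(y)o]$ and a mark within distance $1$ of it. So we can choose $r\in[\beta/20,\beta/10]$ that differs by more than $\eta$ from the distance between the members of any such pair. Say that a segment \emph{hits} the marks at distance less than $r$ from it, and order these marks by their projections to the segment.

Choose a representative of each orbit of marks with $D$-distance $O(V)$ from $o$. Every mark is the image of a representative under a unique element of $\Lambda$. If $h_1,\dots,h_k$ are these elements for the marks hit by $[o,\phi(y)o]$, in order, we set
\[
\theta(y)=(h_1)\,(h_1^{-1}h_2)\cdots(h_{k-1}^{-1}h_k)\,(h_k^{-1}\phi(y)).
\]
If $k=0$, then $\theta(y)$ is the single letter $\phi(y)$. This rule commutes with reversal.

Consider the two sides at $x_i$. Suppose that one of them hits a mark at distance at most $\ell_i-t-1$ from $x_i$. The mark is within $r+\eta$ of the other side, so by the choice of $r$ the other side hits it too. The positions of its two projections differ by at most $2r+\eta\leq0.3\beta$. On one side, the positions of distinct marks differ by at least $\beta-2r\geq0.8\beta$. So the two sides hit the same marks in the same order, up to and including $m_i$. This gives the common prefix $a_i$, which we take to be empty if no mark was created. The central word $c_i$ records the passage from $m_i$ to $m_{i+1}$. The bounds follow from Lemma~\ref{L:shallow}, since $O(n)$ marks lie near any unit interval.
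\end{proof}

\section{From 3-manifolds to systems}\label{S:embed}

We first show that cutting along spheres or tori keeps triangulations small. The argument uses the parallelity bundle, as in~\cite{La1}.

\begin{lemma}\label{L:cut}
Let $M$ be closed and orientable. Let $S$ be a normal surface with exponentially many normal disks, consisting of polynomially many spheres or tori. The manifold $M'$ obtained by cutting along $S$ has a triangulation of polynomial size such that each edge of $M$ is homotopic, with fixed ends, to a concatenation of exponentially many edges of this triangulation and paths in $S$.
\end{lemma}

\begin{proof}
The surface cuts the tetrahedra into cells of bounded complexity. All but $O(|M|)$ of them are prisms between parallel normal disks. Gluing the prisms along their common vertical faces gives an $I$-bundle over a compact surface $\Sigma$. The boundary of $\Sigma$ has $O(|M|)$ edges, since each is adjacent to a cell that is not a prism. Over the interior of $\Sigma$, the horizontal boundary embeds in $\partial M'$. So $\Sigma$ has polynomially many components and polynomial total genus.

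Retriangulate $\Sigma$ with polynomially many triangles, keeping its boundary edges. The prisms over these triangles, together with the cells that were not prisms, decompose $M'$, and we subdivide them into tetrahedra. An edge of $M$ is cut into exponentially many segments. Each is an edge of a cell that was not a prism, or a fiber of the bundle. A fiber can be slid to the fiber over a vertex of the new triangulation, and its ends then move in $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:embed}]
Apply Lemma~\ref{L:cut} to the spheres of (F1) and cap off with cones. Then apply it to the tori of (F2) in the summands made of large pieces. This presents $G=\pi_1(M)$ as the fundamental group of a graph of groups $\mathcal G$ with edge groups $1$ and $\Z^2$. Each vertex group $G_v$ comes from a piece with a triangulation of polynomial size. The piece has finite abelian group, is a torus bundle, or is large.

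Take triangular presentations of $G$ and of the $G_v$ from the triangulations. A path in a torus between vertices on its two sides is homotopic to a loop in the torus, preceded and followed by edge paths of polynomial length. So each generator of $G$ is a product of exponentially many generators of the $G_v$, edges of $\mathcal G$ and elements of edge groups. We will need no bound on the coordinates of these last elements.

\subparagraph*{Step 1: lengths}
We define a subadditive \emph{norm} $\|\cdot\|$ on each $G_v$, which may vanish on nontrivial elements. It will be exponential on generators and polynomial on edge groups. On finite groups it is zero.

For a torus bundle, Cramer's rule gives a surjection $\chi:G_v\to\Z$ with exponential values on the generators, and we put $\|g\|=|\chi(g)|$. Since $G_v$ is polycyclic, Stallings' theorem shows that $\chi$ comes from a fibration with torus fiber. Let $\tau$ be the trace of its monodromy. Either $\tau=2$, or $|\tau-2|$ is the order of the torsion of $H_1(G_v)$. So $|\tau|$ is exponential, and $|\tau|>2$ only for a Sol summand.

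For a large piece, consider the tuples of matrices in $SL_2$ that satisfy each relator up to a fixed sign and give the generators of the boundary groups trace $\pm2$. By (F3) and (F4), there is a geometric representation $\rho$ for which the generators have doubly exponential entries. They therefore move a point $x_0\in\mathbb H$ an exponential distance. The covolume is polynomial: in dimension three by straightening the tetrahedra, and in dimension two because the area is at most $2\pi$ times the rank.

Let $X_v$ be the model of Proposition~\ref{P:lattice} for the image of $\rho$, with $D(o,x_0)$ bounded, and put $\|g\|=\|\rho(g)\|$. Generators have exponential norm by Lemma~\ref{L:shallow}. A parabolic element that moves $x_0$ by $d$ is small at a point within $d+O(1)$ of $x_0$. So the vertex fixed by an edge group is at exponential distance from $o$. After conjugating the edge group by an element of exponential norm, this vertex is at the end of a path $\alpha$ of polynomial length. All elements of the edge group then have polynomial norm.

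It follows that each generator of $G$ has a reduced path with exponentially many syllables, each of exponential norm. Indeed, there are exponentially many cancellations, and each inserts one element of an edge group.

\subparagraph*{Step 2: compression in the tree}
The group $G$ acts freely on the unoriented segments with three edges in the Bass--Serre tree; compare~\cite{WZ}. No element reverses such a segment, since there are no inversions. The pointwise stabilizer is trivial if the segment contains a sphere edge. It is trivial if an inner vertex is hyperbolic, since distinct cusp stabilizers meet trivially. Otherwise it lies in the fiber subgroups of two adjacent Seifert pieces, and these meet trivially.

Fix a lift of each edge of $\mathcal G$, reached by a path with polynomially many edges and trivial syllables. Choose representatives for the orbits of segments whose middle edges are among these lifts. For a generator $y$, list the segments with three edges along the geodesic that it traces. They are the images of representatives under unique elements $h_1,\dots,h_k$. Define $\theta(y)$ by the formula in the proof of Proposition~\ref{P:coding}. Triangles in a tree are tripods, so this is a coding of the identity of $G$ with central words of bounded length.

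Each $h_i$ is the product of a prefix of the reduced path of $y$, an element of an edge group and one of the fixed paths reversed. So every letter has a path with polynomially many syllables, each of exponential norm. Taking the central positions as special, Lemma~\ref{L:coding} factors the identity as
\[
G\longrightarrow G^\sharp*Q\longrightarrow G,
\]
with programs of polynomial size for the first map.

Each relation of $G^\sharp$ is a closed path that becomes trivial after polynomially many cancellations. Each cancellation uses an equation in one $G_v$, saying that a product of syllables and earlier edge-group elements equals an element $q$ of an edge group. A last equation says that the remaining syllable is trivial. Collecting these elements and equations gives triangular presentations $Y_v$ of polynomial size, and homomorphisms $\phi_v:\langle Y_v\rangle\to G_v$ under which generators have exponential norm. For a torus, each $q$ is a generator on both sides; for a sphere, $q=1$. By construction:
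\begin{itemize}
\item[($*$)] Suppose that the groups $\langle Y_v\rangle$ are mapped to the vertex groups of any graph of groups over the same graph, so that the two copies of each $q$ go to the same element of the edge group. Then substituting for the syllables defines a homomorphism from $G^\sharp$ to its fundamental group.
\end{itemize}

\subparagraph*{Step 3: rational coordinates}
For a hyperbolic piece, put $Z_v=0$ and $G'_v=G_v$. For a Seifert piece with fiber $f$, put $Z_v=\Q$ and $G'_v=(G_v\times\Q)/\langle(f,-1)\rangle$. For each torus $T$, write
\[
E=\pi_1(T)\otimes\Q=Z^-\oplus Z^+\oplus E_0,
\]
where $Z^\pm$ are the groups $Z_v$ on its two sides. This is possible because the fibers are not parallel. Complete the fibers to a basis of $E$ by a basis of $E_0$.

Lift the edges of $X_v$ to $G'_v$ arbitrarily, and lift its vertex groups homomorphically. The latter is possible since cyclic and infinite dihedral groups have no rational cohomology in degree two. At a cusp on the side $\pm$, use the lift with values in $Z^\mp\oplus E_0$. Each relator then lifts to an element of $Z_v$, which we take as its weight. The weight of a 2-chain is the value of the lift on its boundary, so (V3) holds. The extended group of this valid model is $G'_v$.

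Now enlarge each cusp vertex group to all of $Z^\mp\oplus E_0$. The model stays valid, by the last sentence of Proposition~\ref{P:test}. Its extended group $G_v^\Q$ is the amalgam of $G'_v$ with the groups $E$ along the subgroups $\pi_1(T)+Z_v$. So it contains $G_v$, and $G_v\cap E=\pi_1(T)$. For a torus bundle put $G_v^\Q=\Q^2\rtimes\Z$, and leave the finite groups unchanged. Let $G^\Q$ be the fundamental group of the enlarged graph of groups. Reduced paths remain reduced, so $G$ embeds in $G^\Q$.

\subparagraph*{Step 4: compression in the large pieces}
Apply Proposition~\ref{P:coding} to $\rho\circ\phi_v$. Declare special the central positions and all positions in the words $\theta(q)$. There are polynomially many of them, and their letters have polynomial norm. Lemma~\ref{L:coding} gives a program $w_y$ of polynomial size for each generator $y$ of $Y_v$, over an alphabet of special letters and blocks.

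Lift this alphabet to $G'_v$, compatibly with inversion. For a letter equal to its inverse this is possible because $Z_v$ is divisible. Write each lifted special letter as a closed path of polynomial length in $X_v$ times an element of $Z_v$. For each cyclic free factor generated by a block, join the base vertex of $X_v$ to a new vertex carrying that group. This does not affect validity, and the new extended group maps to $G_v^\Q$. Choose $z_y\in Z_v$ so that $w_yz_y$ maps to $\phi_v(y)$.

The assignment $y\mapsto w_yz_y$ is a homomorphism into the new extended group, and it sends each $q$ to $\alpha q\bar\alpha$. These two facts follow from polynomially many identities among special letters: the relations $h\bar h=1$, one identity for each product $c_1c_2c_3$, and one for each $\theta(q)$. Each identity says that a closed path of polynomial length equals a sum of specified elements of $Z_v$. By Proposition~\ref{P:test}(b), it is witnessed by a diagram of polynomial size. It is thus a consequence of one equation among labels at each vertex of the diagram, and one equation involving the weights.

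\subparagraph*{Step 5: small coordinates}
Call \emph{scalars} the coordinates of the labels, weights and central elements that occur in the relators, the special letters, the elements $z_y$ and $q$, and the diagrams of Step~4. There are polynomially many. Each lies in $\Q$, or in the cyclic part of one of the vertex groups of Proposition~\ref{P:lattice} that is not a cusp. Keeping the signs of dihedral labels fixed, all equations of Step~4 are homogeneous linear equations in the scalars, with polynomially bounded integer coefficients.

Let $B$ be $\Q$ or one of these cyclic groups. Let $A_B$ be the abelian group generated by one symbol for each scalar in $B$, subject to the equations of Step~4 and to all true relations with boundedly many terms among these scalars. The bound is the one needed in Proposition~\ref{P:test}. If $B=\Q$, we also divide by the torsion. There is an evaluation map $A_B\to B$. The presentation has polynomial size, so its Smith normal form~\cite{KB} describes $A_B$ and all the symbols with polynomially many bits.

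Replace every copy of $B$ by $A_B$, and every scalar by its symbol. The relations with boundedly many terms are unchanged, so the models remain valid. The equations of Step~4 still hold, so we still have homomorphisms from the $\langle Y_v\rangle$, and they agree on the two copies of each $q$.

For a piece with finite abelian group, take the model with one edge, no relators, and the abelianization of $\langle Y_v\rangle$ as its nontrivial vertex group. For a torus bundle, take the bundle group of $(Y_v,\chi\circ\phi_v,\tau)$. It maps to $\Q^2\rtimes\Z$ compatibly with $\phi_v$, because the monodromy makes $\Q^2$ an $R$-module by the Cayley--Hamilton theorem. Finally, add one node and one sphere link for each cyclic factor of the group $Q$ of Step~2.

We have built a valid system $\mathcal S$ of polynomial size. Step~2 and ($*$) give a homomorphism $G\to G(\mathcal S)$, whose programs are obtained by composing programs of polynomial size. Evaluation gives a homomorphism $G(\mathcal S)\to G^\Q$, and the composite is the embedding of Step~3. Hence $G\to G(\mathcal S)$ is injective.
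\end{proof}

\section*{Proofs of the main theorems}

Theorems~\ref{t:word} and~\ref{t:embed} were proved in Sections~\ref{S:systems} and~\ref{S:embed}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We may assume that $M$ is connected. A compressed curve can be lifted to a cover of bounded degree in polynomial time, with one copy of each nonterminal per sheet. The curve is contractible exactly when its lift is closed and contractible. So we may assume that $M$ is orientable.

If $M$ has boundary, we replace it by its double. The double retracts onto $M$, so this does not change the answer. It also creates no Sol summand. Indeed, the new summands are copies of $S^2\times S^1$ and doubles of irreducible manifolds with incompressible boundary. If such a manifold has virtually solvable group, it is an $I$-bundle over the torus or the Klein bottle, and its double is flat.

A certificate of non-contractibility consists of a cover $M'\to M$ of bounded degree, a system $\mathcal S$, a compressed loop in $\mathcal S$ for each edge of $M'$, and a prime $p$. The verifier lifts $\gamma$ and accepts if the lift is not closed. Otherwise it checks that $\mathcal S$ is valid, that the boundary of every triangle of $M'$ is sent to the identity of $G_p(\mathcal S)$, and that the lift of $\gamma$ is not. By Theorem~\ref{t:word} this takes polynomial time.

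If these checks succeed, the lift of $\gamma$ survives under a homomorphism from $\pi_1(M')$, so $\gamma$ is not contractible. Conversely, suppose that $\gamma$ is not contractible. Take the cover of Lemma~\ref{L:plain} and the embedding of Theorem~\ref{t:embed}, using a spanning tree to turn edges into loops. By Theorem~\ref{t:word}, all but exponentially many primes give an accepted certificate. By Chebyshev's estimate, for a suitable polynomial number of bits, at least nine tenths of the primes of that size do so. This proves membership in \coNP.

Apart from the prime, this certificate has size polynomial in $|M|$ alone. We can therefore enumerate the candidates and test them in total time $2^{\poly(|M|)}\poly(|\gamma|)$. If $M$ is Sol-free, any prime will do, and the algorithm is deterministic. In general we use a random prime of the size above. A contractible curve is then always recognized as such, and a non-contractible curve is recognized with probability at least $2/3$.
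\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
The first statement combines Theorem~\ref{t:main} with~\cite[Theorem~1]{CLMP}. By the Poincar\'e conjecture, a closed connected 3-manifold other than the sphere has nontrivial fundamental group. So the loop formed by some edge and a spanning tree is not contractible, and Theorem~\ref{t:main} certifies this.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton. \emph{3-Manifold Groups}. European Mathematical Society, 2015.
\bibitem{BS} J.~A. Baldwin and S.~Sivek. 3-manifold decision problems and Riemann hypotheses. arXiv:2611.06705.
\bibitem{BR} S.~Basu and M.-F. Roy. Bounding the radii of balls meeting every connected component of semi-algebraic sets. \emph{J. Symbolic Comput.} 45, 2010.
\bibitem{Bo} B.~H. Bowditch. Relatively hyperbolic groups. \emph{Internat. J. Algebra Comput.} 22, 2012.
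\bibitem{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.
\bibitem{CLMP} E.~W. Chambers, F.~Lazarus, A.~de Mesmay and S.~Parsa. Algorithms for contractibility of compressed curves on 3-manifold boundaries. arXiv:2012.02352.
\bibitem{CP} \'E.~Colin de Verdi\`ere and S.~Parsa. Deciding contractibility of a non-simple curve on the boundary of a 3-manifold: a computational Loop Theorem. arXiv:2001.04747.
\bibitem{EW} J.~Erickson and K.~Whittlesey. Transforming curves on surfaces redux. \emph{Proc. SODA}, 2013.
\bibitem{HLP} J.~Hass, J.~C. Lagarias and N.~Pippenger. The computational complexity of knot and link problems. \emph{J. ACM} 46, 1999.
\bibitem{HLS} D.~Holt, M.~Lohrey and S.~Schleimer. Compressed decision problems in hyperbolic groups. arXiv:1808.06886.
\bibitem{HR} D.~Holt and S.~Rees. The compressed word problem in relatively hyperbolic groups. arXiv:2005.13917.
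\bibitem{Ho} J.~Howie. The solution of length three equations over groups. \emph{Proc. Edinburgh Math. Soc.} 26, 1983.
\bibitem{JT} W.~Jaco and J.~L. Tollefson. Algorithms for the complete decomposition of a closed 3-manifold. \emph{Illinois J. Math.} 39, 1995.
\bibitem{KB} R.~Kannan and A.~Bachem. Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix. \emph{SIAM J. Comput.} 8, 1979.
\bibitem{KR} I.~Kapovich and K.~Rafi. On hyperbolicity of free splitting and free factor complexes. \emph{Groups Geom. Dyn.} 8, 2014.
\bibitem{Ka} M.~Kapovich. \emph{Hyperbolic Manifolds and Discrete Groups}. Birkh\"auser, 2001.
\bibitem{KL} D.~K\"onig and M.~Lohrey. Evaluating matrix circuits. arXiv:1502.03540.
\bibitem{Ku1} G.~Kuperberg. Knottedness is in NP, modulo GRH. \emph{Adv. Math.} 256, 2014.
\bibitem{Ku2} G.~Kuperberg. Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization. \emph{Pacific J. Math.} 301, 2019.
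\bibitem{La1} M.~Lackenby. The efficient certification of knottedness and Thurston norm. arXiv:1604.00290.
\bibitem{La2} M.~Lackenby. Incompressible surfaces, hierarchies and unknot recognition. arXiv:2607.23350.
\bibitem{LR} F.~Lazarus and J.~Rivaud. On the homotopy test on surfaces. \emph{Proc. FOCS}, 2012.
\bibitem{Lo} M.~Lohrey. \emph{The Compressed Word Problem for Groups}. Springer, 2014.
\bibitem{Mi} A.~Mijatovi\'c. Triangulations of fibre-free Haken 3-manifolds. \emph{Pacific J. Math.} 219, 2005.
\bibitem{Ol} Y.~Ollivier. Sharp phase transition theorems for hyperbolicity of random groups. \emph{Geom. Funct. Anal.} 14, 2004.
\bibitem{Pa} P.~Papasoglu. An algorithm detecting hyperbolic groups. In \emph{Geometric and Computational Perspectives on Infinite Groups}, American Mathematical Society, 1996.
\bibitem{PR} W.~Plandowski and W.~Rytter. Application of Lempel--Ziv encodings to the solution of word equations. \emph{Proc. ICALP}, 1998.
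\bibitem{RRRS} S.~Raskhodnikova, D.~Ron, R.~Rubinfeld and A.~Smith. Sublinear algorithms for approximating string compressibility. \emph{Algorithmica} 65, 2013.
\bibitem{RS} E.~Rips and Z.~Sela. Canonical representatives and equations in hyperbolic groups. \emph{Invent. Math.} 120, 1995.
\bibitem{Se} J.-P. Serre. \emph{Trees}. Springer, 1980.
\bibitem{SZ} A.~Sisto and S.~Zbinden. Nearly-linear solution to the word problem for 3-manifold groups. arXiv:2407.18029.
\bibitem{We} A.~Weil. On discrete subgroups of Lie groups, I and II. \emph{Ann. of Math.} 72, 1960, and 75, 1962.
\bibitem{WZ} H.~Wilton and P.~Zalesskii. Profinite properties of graph manifolds. \emph{Geom. Dedicata} 147, 2010.
\bibitem{Ze} R.~Zentner. Integer homology 3-spheres admit irreducible representations in $SL(2,\mathbb C)$. \emph{Duke Math. J.} 167, 2018.
\end{thebibliography}

\end{document}
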